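\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\setlist{itemsep=1pt,topsep=3pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\desc}{desc}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}

\title{Multiscale Resilience and Testing in Edit Distance}
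\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For dense graphs it is known which properties can be tested with a constant number of queries, and that the distance to any such property can be estimated with a constant number of queries. For ordered structures, results of this kind have required an assumption on the property, such as the earthmover resilience of Ben-Eliezer and Fischer.

We show that no assumption is needed when strings are compared in edit distance. An arbitrary property of strings over a finite alphabet is tolerantly testable with a constant number of queries if and only if it is \emph{multiscale resilient}: it approximately survives cutting and reordering at all length scales, apart from a bounded number of them. Moreover, the edit distance to every such property can be estimated with a constant number of queries.

The same method characterizes the tolerantly testable properties of images under a two-dimensional analogue of edit distance. In Hamming distance, it shows that tolerant testability implies estimability for a class that includes connectivity and the local properties that have a removal lemma. It also shows that a code for insertions and deletions with a constant-query tolerant test has only a bounded number of codewords.
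\end{abstract}

\section{Introduction}
\label{sec:intro}

A \emph{property test} reads a few entries of a large input and decides whether the input has a given property $\cP$ or is far from having it \cite{RS96,GGR98}. The inputs in this paper are \emph{strings}, \emph{images} and, more generally, $d$-dimensional arrays over a finite alphabet $\Sigma$.

An \emph{$(\eps,\delta)$-tolerant test} \cite{PRR06} accepts inputs that are $\delta$-close to $\cP$ and rejects inputs that are $\eps$-far from $\cP$, each with probability at least $2/3$. The property is \emph{tolerantly testable} if for every $\eps>0$ there is such a test, for some $\delta>0$, where $\delta$ and the number of queries do not depend on the size of the input. It is \emph{estimable} if the distance to $\cP$ can be approximated to any constant additive error with a constant number of queries. Estimability is on its face a much stronger requirement. A tolerant test only has to work in a tiny neighborhood of $\cP$, and may say nothing about whether the distance is $0.2$ or $0.3$. We study the following question.
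\begin{center}
\emph{Which properties of ordered structures are tolerantly testable,\\ and are all of them estimable?}
\end{center}

\subsection{Previous works: Characterizations in Hamming distance}

For dense graphs the answer is known. Fischer and Newman \cite{FN07} proved that every testable graph property is estimable, and Alon, Fischer, Newman and Shapira \cite{AFNS09} characterized these properties in terms of regular partitions. Both results extend to hypergraphs \cite{JKKO17}. The cost of passing from testing to estimation was reduced by Gishboliner, Kushnir and Shapira \cite{GKS23}, and Carenini and Seth \cite{CS26} recently made it polynomial.

These results use the invariance of graph properties under relabeling. Properties of strings and images have no such invariance, and they can be testable without being tolerantly testable \cite{FF06}. Ben-Eliezer and Fischer \cite{BF18} recovered the theory for the \emph{earthmover resilient} (ER) properties, which are roughly those that approximately survive moving every element a short distance. They showed that ER string properties are always testable, and that tolerantly testable ER properties of images and ordered graphs are estimable. Earthmover resilience is a strong assumption. It fails for connectivity and for typical local properties, since moving elements even a constant distance destroys adjacency. Among the directions raised in \cite{BF18} are to find other wide classes that admit a characterization, and to study the problem for distances other than the Hamming distance.

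\subsection{From Hamming distance to edit distance}

The Hamming distance ignores the order of a string: it is unchanged when the positions are permuted. Characterizing all testable string properties in Hamming distance therefore amounts to characterizing all testable properties of all finite functions. The standard distance that does see the order is the \emph{edit distance}, which counts insertions, deletions and substitutions.

In edit distance, a test may need to look at the input on scales between $1$ and $n$. Consider the string $0^\ell1^\ell0^\ell1^\ell\cdots$ of length $n$, with $\ell=\sqrt n$. It is far from the analogous string with runs of length $n^{1/3}$. Yet the two have almost the same letter frequencies in every interval of linear length, and almost the same frequencies of short substrings. Queries at distance about $\ell$ from each other do tell them apart. In general a test may use several such scales, choose them at random, and exploit exact arithmetic relations among its queries.
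\begin{center}
\emph{Is there a characterization that holds for {\bf all} properties of strings in edit distance?}
\end{center}

\subsection{Our contributions}

We answer this question positively.

\paragraph{Multiscale resilient properties}
An \emph{$(a,b)$-rearrangement} of a string of length $n$ cuts it into $O(n/a)$ pieces and reorders them so that no letter moves by more than $b$. It preserves what is seen on scales well below $a$ or well above $b$, and may destroy everything in between. A property is \emph{multiscale resilient} if for every $\eps>0$ and $n$ there are pairs
\[
1\le a_1<b_1\le a_2<b_2\le\dots\le a_D<b_D\le n
\]
for which the following two conditions hold. First, $D$ and the gaps $a_1,\,a_2/b_1,\dots,n/b_D$ are bounded in terms of $\eps$. Second, applying an $(a_1,b_1)$-rearrangement, then an $(a_2,b_2)$-rearrangement, and so on, to a string in $\cP$ always gives a string that is $\eps$-close to $\cP$.

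The case of a single pair $(1,\delta n)$, with closeness measured in Hamming distance, is essentially earthmover resilience. For the property of being equal to the string $0^\ell1^\ell0^\ell1^\ell\cdots$ above, one can take two pairs, of order $(1,\eps\ell)$ and $(\ell/\eps,\eps n)$. Each list of pairs has an associated \emph{canonical algorithm}. It samples random blocks of length $a_D$, then random blocks of length $a_{D-1}$ inside them, and so on. Formal definitions appear in Section~\ref{sec:prelims}.

\paragraph{The new results}
Our main theorem makes no assumption on the property.

\begin{theorem}
\label{thm:strings}
Let $\cP$ be any property of strings over a finite alphabet. In edit distance, the following conditions are equivalent.
\begin{enumerate}
\item $\cP$ is tolerantly testable.
\item $\cP$ is multiscale resilient.
\item $\cP$ is estimable by canonical algorithms.
\item $\cP$ is estimable.
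\end{enumerate}
\end{theorem}

The passage from testing to estimation is uniform in the property, and a single test suffices for it.

\begin{theorem}
\label{thm:uniform}
For every $\Sigma$, $q$ and $\delta,\gamma>0$ there is $Q$ with the following property. If a nonempty set $\cP\subseteq\Sigma^n$ has a $q$-query $(\eps,\delta)$-tolerant test in edit distance, then the relative edit distance to $\cP$ can be estimated within $\eps+\gamma$ using $Q$ non-adaptive queries.
\end{theorem}

A deletion together with an insertion slides an interval by one step. For images we accordingly allow any axis-parallel box to slide by one step, at a cost equal to the size of its boundary. We call the resulting metric the \emph{slide distance}. For strings it equals the edit distance up to a factor of $3/2$. A \emph{shuffle} is a sequence of rearrangements as above in which the pieces are aligned cubes.

\begin{theorem}
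\label{thm:images}
Let $\cP$ be any property of images, or of $d$-dimensional arrays. In slide distance, the following conditions are equivalent.
\begin{enumerate}
\item $\cP$ is tolerantly testable.
\item $\cP$ is shuffle resilient.
\item $\cP$ is tolerantly testable by canonical algorithms.
\end{enumerate}
\end{theorem}

We also obtain a result in Hamming distance. Call $\cP$ \emph{slide resilient} if arrays that are close to $\cP$ in slide distance are close to it in Hamming distance. This class contains all ER string properties, connectivity of images, and all local properties that have a removal lemma (Subsection~\ref{subsec:resilience}).

\begin{theorem}
\label{thm:hamming}
Let $\cP$ be a slide resilient property of $d$-dimensional arrays. In Hamming distance, the following conditions are equivalent.
\begin{enumerate}
\item $\cP$ is tolerantly testable.
\item $\cP$ is shuffle resilient.
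\item $\cP$ is testable by canonical algorithms.
\item $\cP$ is estimable.
\end{enumerate}
\end{theorem}

The characterization also yields impossibility results. In Hamming distance there are arbitrarily large codes with constant-query tolerant tests, such as the Hadamard cod e \cite{BLR93}. For insertions and deletions there are none, whatever the block length.

\begin{corollary}
\label{cor:codes}
For every $\Sigma$, $q$ and $\rho,\delta>0$ there is $N$ with the following property. If the words of $\mathcal C\subseteq\Sigma^n$ are at pairwise edit distance at least $\rho n$, and $\mathcal C$ has a $q$-query $(\rho/10,\delta)$-tolerant test in edit distance, then $|\mathcal C|\le N$.
\end{corollary}

\begin{remark}
Tolerance cannot be dropped from Theorem~\ref{thm:strings}; see Proposition~\ref{prop:intolerant}. For images, Theorem~\ref{thm:hamming} is incomparable with the results of \cite{BF18}. Connectivity is slide resilient but not ER, and the property that all rows are equal is ER but not slide resilient. Our results do not cover ordered graphs.
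\end{remark}

\subsection{Related work}

\paragraph{Other characterizations for strings}
Blais and Yoshida \cite{BY19} characterized the properties that are testable from a constant number of uniform samples. Their condition is approximate invariance under permutations within a bounded number of parts. Our condition is similar in form, but it involves a nested family of partitions, and it applies to tests that choose their own queries. If moving a whole substring counts as one edit, then a string is approximately determined by the frequencies of its short substrings, as shown by Fischer, Magniez and de Rougemont \cite{FMR10}. This is false for the usual edit distance, where testing has been studied for specific families such as regular languages \cite{BS21}.

\paragraph{Local decoding of insertions and deletions}
The earlier work closest to our proof concerns locally decodable codes. Blocki, Cheng, Grigorescu, Li, Zheng and Zhu \cite{BCGLZZ21} used random deletions on many scales to smooth the queries of a decoder. Gupta \cite{Gup24} proved that constant-query local decoding against deletions is impossible, by showing that the answers to smoothed queries are approximately determined by a short description of the codeword. Our use of noise on several scales, and our induction over clusters of queries in Subsection~\ref{subsec:critical}, follow the same lines of thought. What we add is an explicit family of transformations that the smoothed algorithm cannot detect. These can be applied to an edit script as well as to a string, and this is what gives estimability.

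\paragraph{Regularity across scales}
We use the classical fact that the local averages of a bounded function change substantially on only a few scales; see for example \cite{JKRW98}. Mao and Rubinstein \cite{MR26} recently used a fact of this kind to approximate the edit distance between two strings.

\section{Preliminaries}
\label{sec:prelims}

We write $[n]=\{0,\dots,n-1\}$. An \emph{array} is a function $x\colon[n]^d\to\Sigma$; strings have $d=1$ and images have $d=2$. The dimension $d$ and the alphabet $\Sigma$, with $|\Sigma|\ge2$, are fixed, and all constants may depend on them. Logarithms are binary. For $g\in\Z^d$ let $|g|$ be its $\ell_\infty$ norm. The difference of two positions is computed in $\Z^d$. When a vector is added to a position, the result is reduced modulo $n$. We write $\TV$ for total variation distance.

\subsection{Distances and tests}

Let $\Delta_H$ be the Hamming distance divided by $n^d$. For words $u,v$ let $\ed(u,v)$ be their edit distance, and for strings of length $n$ let $\Delta_E=\ed/n$.

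\begin{definition}[Slide distance]
Let $B\subseteq[n]^d$ be a product of intervals, and let $\partial B$ be the set of points of $B$ that have a neighbor in $\Z^d\setminus B$. A \emph{slide} of $B$ shifts the contents of $B$ cyclically by one step along one axis, in either direction, and costs $|\partial B|$. Changing one entry costs $1$. The \emph{slide distance} $\Delta_S(x,y)$ is the least total cost of turning $x$ into $y$, divided by $n^d$.
\end{definition}

This is a metric, and $\Delta_S\le\Delta_H$. For strings, a slide is a deletion and an insertion, and a deletion and an insertion can be simulated by a slide and a substitution. Hence $\Delta_E\le\Delta_S\le\frac32\Delta_E$.

A \emph{property} $\cP$ consists of a set of arrays of side $n$ for each $n$. We assume that these sets are nonempty, since the other values of $n$ are trivial. For a distance $\Delta$, we let $\Delta(x,\cP)$ be the distance from $x$ to the nearest member of $\cP$ of the same size. We say that $x$ is \emph{$\eps$-close} to $\cP$ if $\Delta(x,\cP)\le\eps$, and \emph{$\eps$-far} otherwise. Algorithms know $n$ and $\cP$, succeed with probability at least $2/3$, and are charged only for queries. A property is \emph{testable} if for every $\eps$ it has an $(\eps,0)$-tolerant test whose number of queries is independent of $n$. An estimator with error $\eps/3$ gives an $(\eps,\eps/3)$-tolerant test, so estimable properties are tolerantly testable.

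\subsection{Scale systems, rearrangements and shuffles}

\begin{definition}[Scale system]
A \emph{scale system} for $n$ is a list $\cS$ of $D\ge0$ pairs $(a_j,b_j)$ of powers of two, with $1\le a_1<b_1\le a_2<\dots\le a_D<b_D\le n$. Its \emph{depth} is $D$ and its \emph{width} is $n\prod_j(a_j/b_j)$. Its \emph{complexity} is the larger of the two.
\end{definition}

The width is the product of the gaps $a_1,a_2/b_1,\dots,n/b_D$. To \emph{shrink} $\cS$ by a power of two $B$, replace each $b_j$ by $b_j/B$ and discard the pairs with $b_j/B\le a_j$. This multiplies the width by at most $B^D$.

\begin{definition}[Rearrangement]
A bijection $\sigma$ of $[n]^d$ is an \emph{$(a,b)$-rearrangement} if $|\sigma(t)-t|\le b$ for all $t$, and for each standard basis vector $e$ we have $\sigma(t+e)\neq\sigma(t)+e$ for at most a $2/a$ fraction of the positions $t$. An \emph{$\cS$-rearrangement} is a composition $\sigma_D\circ\dots\circ\sigma_1$, where $\sigma_j$ is an $(a_j,b_j)$-rearrangement.
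\end{definition}

A bijection acts on arrays by moving entries: $(\sigma x)(\sigma(t))=x(t)$. If $\sigma$ is an $(a,b)$-rearrangement and $g\in\Z^d$, a union bound along a lattice path from $t$ to $t+g$ gives
\begin{equation}
\label{eq:rigid}
\Pr_t\big[\sigma(t+g)\ne\sigma(t)+g\big]\le 2d|g|/a .
\end{equation}

\begin{definition}[Shuffle]
The \emph{level-$j$ cells} of $\cS$ are the cubes of the aligned grid of side $b_j$, intersected with $[n]^d$. The \emph{level-$j$ blocks} are the cubes of the aligned grid of side $a_j$ that are contained in $[n]^d$. A \emph{level-$j$ shuffle} permutes, by translations, the level-$j$ blocks inside each level-$j$ cell, and fixes all other positions. The \emph{$\cS$-shuffles} are the elements of the group generated by the shuffles of all levels.
\end{definition}

A level-$j$ shuffle is an $(a_j,b_j)$-rearrangement. If $j<j'$, then a level-$j'$ shuffle translates each level-$j$ cell onto a level-$j$ cell, so it normalizes the group of level-$j$ shuffles. Thus every $\cS$-shuffle can be written as $\pi_D\circ\dots\circ\pi_1$ with $\pi_j$ of level $j$. In particular it is an $\cS$-rearrangement. A shuffle of a system obtained by shrinking $\cS$ is also an $\cS$-shuffle.

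\subsection{Resilience}
\label{subsec:resilience}

\begin{definition}[Multiscale resilience]
A string property $\cP$ is \emph{multiscale resilient} if for every $\eps>0$ there is $w$ such that for every $n$, some scale system $\cS$ of complexity at most $w$ satisfies $\Delta_E(\sigma y,\cP)\le\eps$ for all $y\in\cP$ of length $n$ and all $\cS$-rearrangements $\sigma$.
\end{definition}

\begin{definition}[Shuffle resilience]
A property $\cP$ is \emph{shuffle resilient} in a distance $\Delta$ if for every $\eps>0$ there are $\delta>0$ and $w$ such that for every $n$, some scale system $\cS$ of complexity at most $w$ satisfies $\Delta(\pi x,\cP)\le\eps$ for all $x$ with $\Delta(x,\cP)\le\delta$ and all $\cS$-shuffles $\pi$.
\end{definition}

Shuffles preserve the Hamming distance, so for $\Delta_H$ it is equivalent to require this only for $x\in\cP$.

\begin{definition}[Slide resilience]
A property $\cP$ is \emph{slide resilient} if for every $\eps>0$ there is $\delta>0$ such that $\Delta_S(x,\cP)\le\delta$ implies $\Delta_H(x,\cP)\le\eps$.
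\end{definition}

\paragraph{Examples of slide resilient properties}
A slide of a string consists of fewer than $n$ swaps of adjacent letters, and substitutions can be postponed until after all slides. Hence ER string properties are slide resilient.

Suppose that $\cP$ is defined by forbidding some consecutive patterns of side $k$, and that it has a removal lemma: arrays with $o(n^d)$ forbidden occurrences are $o(1)$-close to $\cP$ in Hamming distance. This holds for most large single patterns \cite{BKR17}. A move of cost $c$ increases the number of occurrences by at most $k^dc$, so $\cP$ is slide resilient.

Similarly, a move of cost $c$ changes the number of black components of an image by $O(c)$. An image with $O(\delta n^2)$ components can be made connected by changing $O(\sqrt\delta\, n^2)$ pixels: draw a grid of spacing $1/\sqrt\delta$ and join each component to it. So connectivity is slide resilient.

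\subsection{Canonical algorithms}

Fix a scale system $\cS$ and an integer $r$, and regard the whole array as a block of level $D+1$. The \emph{sample} of a level-$1$ block is its content. The sample of a level-$(j+1)$ block lists, for each untruncated level-$j$ cell in it, $r$ independent samples of uniformly random level-$j$ blocks of that cell. An algorithm is \emph{canonical} if its output depends only on the sample of the whole array, and not on which blocks were chosen. It is non-adaptive, and makes at most $r^Dw^d$ queries if $\cS$ has complexity $w$. Its output has the same distribution on $x$ and on any $\cS$-shuffle of $x$.

When we say that $\cP$ is testable or estimable by canonical algorithms, we require $r$ and the complexity of $\cS$ to be independent of $n$. For strings, the case $D=1$, $a_1=1$ corresponds to the piecewise-canonical tests of \cite{BF18}.

\subsection{The invariance theorem}

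All of our results rest on the following statement about arbitrary query distributions. For an array $y$ and a tuple of positions $\mathbf t=(t_1,\dots,t_q)$, write $y(\mathbf t)=(y(t_1),\dots,y(t_q))$.

\begin{theorem}
\label{thm:invariance}
For every $q\ge2$ and $\delta,\eta\in(0,1)$ there is $w$ for which the following holds. Let $\cQ$ be a distribution on $q$-tuples of distinct positions in $[n]^d$. Then there are a scale system $\cS$ of complexity at most $w$ and a random map $\nu\colon[n]^d\to[n]^d$ such that:
\begin{enumerate}[(a)]
\item $\Delta_S(y\circ\nu,y)\le\delta$ for every array $y$ and every outcome of $\nu$.
\item For every array $y$ and every $\cS$-rearrangement $\sigma$,
\[
\E_{\mathbf t\sim\cQ}\ \TV\big((y\circ\nu)(\mathbf t),\ ((\sigma y)\circ\nu)(\mathbf t)\big)\le\eta,
\]
where for each $\mathbf t$ the two distributions are over the choice of $\nu$.
\end{enumerate}
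\end{theorem}

The proof is given in Sections~\ref{sec:scales} and~\ref{sec:invariance}.

\section{Proof outline}

\paragraph{Tolerance to noise}
A tolerant test remains valid when we add a little noise to its input. Our noise acts on boundedly many scales $L_1\ll\dots\ll L_K$. On scale $L_i$ it cuts the input into boxes that are much longer than $L_i$, and shifts each box by a random amount of order $L_i$. We choose the scales so that two queries are rarely at distance close to any $L_i$. The queries then form a tree of clusters, and the noise shifts different clusters independently.

\paragraph{Heavy and diffuse scales}
Consider how often the test uses a pair of queries at distance about $2^s$. Only boundedly many scales $s$ are used often, and the rearrangements will leave these \emph{heavy} scales intact. Most of the test's weight may nevertheless lie on \emph{diffuse} scales, each of which is used very rarely. We cannot protect all of them, and we cannot afford noise on all of them. Instead we split them into many ranges, each of small weight.

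\paragraph{Most ranges are invisible}
Fix the input. The probability that a cluster sees a given pattern is a function of the cluster's location. The local averages of a bounded function change on only a few ranges, and on any other range it does not matter where exactly the cluster is placed. Many different functions arise in this way, but we show by induction on the tree that they are approximated by a family whose size does not depend on the number of ranges. So only a few ranges matter for this input, and the test rarely uses them. A second induction on the tree then compares the input with its rearrangement.

\paragraph{Resilience to estimability}
A canonical algorithm can learn the input up to a shuffle and a few substitutions. It therefore suffices to show that the distance to $\cP$ hardly changes under shuffles. For strings, take an optimal edit script from $x$ to some $y\in\cP$, and shuffle the script together with $x$. Its cost is almost unchanged, and its new target is a rearrangement of $y$. By resilience, this target is close to $\cP$.

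\section{Discussion and open problems}

\paragraph{Ordered graphs}
The natural edit operations on an ordered graph are inserting or deleting a vertex and changing an edge. Does tolerant testability imply estimability in this metric? Our proof does not apply, because a test can use one scale for rows and another for columns. An input can then change its behavior along a whole curve of pairs of scales, as the matrix $\operatorname{sign}\cos(2\pi st/n)$ does.

\paragraph{Estimating the slide distance}
Theorem~\ref{thm:images} does not assert estimability. In one dimension, blocks that have been stretched by different amounts can be concatenated in any order. In two dimensions they need not fit together, and we do not know whether the implication holds.

\paragraph{Query complexity}
The bound on $Q$ given by our proof of Theorem~\ref{thm:uniform} is at least of tower type. In view of \cite{CS26}, it is natural to ask for the true dependence on $q$ and $\delta$.

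\section{Scales and noise}
\label{sec:scales}

In this section and the next, fix $q,\delta,\eta,n$ and $\cQ$ as in Theorem~\ref{thm:invariance}.

\subsection{Choosing the scales}

Put $\kappa=\min\{\delta/(12d^2),\ \eta/(40dq)\}$. Given $\alpha\in(0,1/2]$, define the following constants, in this order:
\begin{gather*}
h=\lceil q^2/\alpha\rceil+2,\qquad \lambda=\lceil\log(2h/\kappa)\rceil,\qquad W=2^{3\lambda h+\lambda+1},\\
\beta=\frac{\eta}{400q^2|\Sigma|^qW^d},\qquad J=1+\lfloor34d/\beta^2\rfloor,\\
N_0=|\Sigma|,\qquad N_{k+1}=N_k+\big(1+N_kJ+N_kh(2dW/\beta+1)^d\big)^q,\\
\theta=\frac{\eta}{8JN_q},\qquad K_0=h+\frac{2q^2}{\theta},\qquad
\lambda'=\Big\lceil\log\max\Big\{W,\frac d\beta,\frac{2K_0}\kappa\Big\}\Big\rceil,\qquad
\alpha'=\frac{\theta}{16K_0\lambda'} .
\end{gather*}
Note that $\lambda'\ge3\lambda$ and $\alpha'<\alpha$.

The \emph{scale} of a nonzero vector $g$ is $\lfloor\log|g|\rfloor$, and the scale of a pair of positions is the scale of their difference. It lies in $\{0,\dots,m\}$, where $m=\lfloor\log n\rfloor$. The \emph{weight} $\mu(s)$ of a scale $s$ is the expected number of pairs of scale $s$ in a tuple drawn from $\cQ$. The total weight is at most $q^2$.

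Start with $\alpha=1/2$ and iterate the map $\alpha\mapsto\alpha'$. The sets $\{s:\alpha'\le\mu(s)<\alpha\}$ that arise are disjoint, so one of the first $\lceil8q^2/\eta\rceil$ of them has weight at most $\eta/8$. Fix the corresponding $\alpha$. All the constants above are now bounded in terms of $q,\delta,\eta$.

Call $s$ \emph{heavy} if $\mu(s)\ge\alpha$ or $s\in\{0,m\}$. A scale that is not heavy is \emph{diffuse} if $\mu(s)<\alpha'$, and \emph{medium} otherwise. There are at most $h$ heavy scales, and the medium scales have total weight at most $\eta/8$.

If $n<W$, then Theorem~\ref{thm:invariance} holds with the empty scale system and with $\nu$ the identity. So assume that $n\ge W$.

\begin{lemma}
\label{lem:cuts}
There are scales $0=s_0<s_1<\dots<s_K\le m$, with $1\le K\le K_0-1$, each labeled \emph{main} or \emph{auxiliary}, such that the following holds. Put $\lambda_i=\lambda$ if $s_i$ is main and $\lambda_i=\lambda'$ otherwise. Let \emph{range $i$} be the set of scales in $[s_i,s_{i+1})$, where $s_{K+1}=m+1$.
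\begin{enumerate}[(i)]
\item At most $h$ of the $s_i$ are main, and $\sum_i2^{-\lambda_i}\le\kappa$.
\item $s_{i+1}-s_i\ge\max\{\lambda_i,\lambda_{i+1}\}$ for $i<K$, and $s_K+\lambda_K\le m$.
\item For $i\ge1$, no heavy scale lies in $[s_i-\lambda_i,\,s_i+\lambda_i)$.
\item If range $i$ contains a heavy scale $s$, then $s_i$ is main and $2^{s+1}\le W2^{s_i}$. In particular, $n<W2^{s_K}$.
\item The diffuse scales in each range have total weight at most $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
List the heavy scales in increasing order and split them into groups, starting a new group whenever two consecutive ones differ by more than $3\lambda$. Since $n\ge W$, there are at least two groups. The main scales are $0$ and the scales $s-\lambda$, where $s$ is the least element of a group other than the first.

Call a scale \emph{free} if it is at distance more than $3\lambda'$ from every heavy scale. At most $7h\lambda'$ scales are not free. Scan the scales upwards. Declare $s$ auxiliary if it is free and the diffuse scales in $[s',s)$ have weight at least $\theta/2$, where $s'$ is the previous auxiliary scale, or $0$ if there is none.

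There are at most $2q^2/\theta$ auxiliary scales, so $K+1\le K_0$. Also $h2^{-\lambda}+K_02^{-\lambda'}\le\kappa$, which gives (i).

Two auxiliary scales differ by at least $\theta/(2\alpha')\ge\lambda'$. An auxiliary scale and a main scale differ by at least $2\lambda'$, and two main scales differ by at least $2\lambda$. No scale between a main scale and the top of its group is free. In particular $s_K$ is main, and $s_K+\lambda$ is heavy. These facts give (ii) and (iii). They also give (iv), because the top of a group exceeds its main scale by at most $\lambda+3\lambda h$.

For (v), consider an interval that starts at $0$ or at an auxiliary scale and ends just before the next auxiliary scale, or at $m$. The part before its last free scale has diffuse weight less than $\theta/2$. The rest consists of at most $1+7h\lambda'$ scales, so it has diffuse weight at most $(1+7h\lambda')\alpha'\le\theta/2$. Every range lies in such an interval.
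\end{proof}

Put $L_i=2^{s_i}$, $\Lambda_i=2^{\lambda_i}$ and $M_i=\Lambda_iL_i$. By (ii), we have $M_i\le n$ and $M_{i+1}\ge2M_i$.

\subsection{The noise}

For each $1\le i\le K$, take a grid of cubes of side $M_i$ with a uniformly random offset. It partitions $[n]^d$ into \emph{level-$i$ boxes}. Give each level-$i$ box a uniformly random vector in $[L_i]^d$, and let $R_i(t)$ be the vector of the box that contains $t$. All these choices are independent. Define
\[
\nu(t)=t+\sum_{i=1}^KR_i(t).
\]

\begin{lemma}
\label{lem:cost}
For every $y$ and every outcome of $\nu$, we have $\Delta_S(y\circ\nu,y)\le\delta$.
\end{lemma}

\begin{proof}
Let $z_i(t)=y\big(t+\sum_{j\ge i}R_j(t)\big)$, so that $z_{K+1}=y$ and $z_1=y\circ\nu$. We bound the cost of turning $z_{i+1}$ into $z_i$.

The level-$j$ grid cuts each axis into at most $3n/M_j$ intervals. Hence the boundaries of the level-$i$ boxes have total size at most $6dn^d/M_i$. Using at most $dL_i$ slides per box, shift each level-$i$ box cyclically, so that position $t$ holds $z_{i+1}(t+R_i(t))$ whenever $t+R_i(t)$ does not pass the end of the box. This costs at most $6d^2n^d/\Lambda_i$.

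The result agrees with $z_i$ at $t$, unless some coordinate of $t$ is among the last $L_i$ points of its level-$j$ interval for some $j\ge i$. The number of such $t$ is at most $\sum_{j\ge i}3dL_in^d/M_j\le6dn^d/\Lambda_i$, and we correct them by substitutions. Summing over $i$ gives $\Delta_S(y\circ\nu,y)\le12d^2\kappa\le\delta$.
\end{proof}

This proves part (a) of Theorem~\ref{thm:invariance}.

\subsection{The tree of clusters}

Call a tuple $\mathbf t$ \emph{clean} if none of its pairs has a medium scale, and none has a diffuse scale in $\bigcup_{i\le K}[s_i-\lambda',s_i+\lambda')$. Then
\begin{equation}
\label{eq:clean}
\Pr_{\mathbf t\sim\cQ}[\mathbf t\text{ is not clean}]\le\eta/8+2K_0\lambda'\alpha'\le\eta/4 .
\end{equation}

Fix a clean tuple. By Lemma~\ref{lem:cuts}(iii), for $i\ge1$ no two of its queries are at a distance in $[L_i/\Lambda_i,M_i)$. So being at distance less than $L_i$ is an equivalence relation on the queries. Its classes are the \emph{level-$i$ clusters}. The level-$0$ clusters are the single queries.

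Form a tree whose nodes are the distinct sets that are clusters of some level, together with one additional node, the root. For a non-root node $c$, let $p(c)$ be the largest $i$ for which $c$ is a level-$i$ cluster. The parent of $c$ is the level-$(p(c)+1)$ cluster that contains $c$, or the root if $p(c)=K$. All children of a node $v$ have the same value of $p$, which we denote by $i(v)$. An internal non-root node $v$ has at least two children and satisfies $i(v)<p(v)$. So there are fewer than $2q$ non-root nodes, and each has height less than $q$.

Let $U_c$ be uniform in $[L_{p(c)}]^d$, independently for all non-root nodes $c$. The \emph{ideal sample} is the tuple $\tilde{\mathbf t}$ given by $\tilde t_k=t_k+\sum_{c\ni t_k}U_c$.

\begin{lemma}
\label{lem:ideal}
If $\mathbf t$ is clean, then $\TV\big((\nu(t_1),\dots,\nu(t_q)),\tilde{\mathbf t}\big)\le\eta/8$.
\end{lemma}

\begin{proof}
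Distinct level-$i$ clusters are at distance at least $M_i$, so they never meet the same level-$i$ box. Two queries in one level-$i$ cluster are separated by the level-$i$ grid with probability at most $d/\Lambda_i$. Hence, except with probability $dq\kappa$, every level-$i$ cluster lies in a single level-$i$ box for every $i\ge1$. Condition on grids for which this holds.

Now each node $c$ receives one independent shift for each level $i\ge1$ at which it is a cluster. Let $p=p(c)$. If $p=0$ there is no shift, and $U_c=0$. Otherwise the sum of the shifts is a uniform vector in $[L_p]^d$ plus an independent vector of norm at most $2L_{p-1}$. It is therefore within total variation distance $2dL_{p-1}/L_p\le2d\kappa$ of $U_c$. Summing over the nodes, the total error is at most $5dq\kappa\le\eta/8$.
\end{proof}

For $H\colon[n]^d\to[0,1]$ define
\[
A_iH(t)=\E_{g\in[L_i]^d}H(t+g).
\]
Norms of functions are taken with respect to the uniform probability measure on $[n]^d$. The operator $A_i$ is a contraction in $L^1$, and
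\begin{equation}
\label{eq:lip}
|A_iH(t+g)-A_iH(t)|\le d|g|/L_i .
\end{equation}
We will often use that $|\prod_c\xi_c-\prod_c\xi'_c|\le\sum_c|\xi_c-\xi'_c|$ for numbers in $[0,1]$.

The \emph{anchor} of a non-root node is its query of least index, and the anchor of the root is $0$. The \emph{offset} $g_c$ of a non-root node $c$ is its anchor minus the anchor of its parent. Given an array $y$ and a word $u\in\Sigma^q$, define
\begin{equation}
\label{eq:feature}
H_{\{t_k\}}(t)=\mathbf 1[y(t)=u_k],\qquad
H_v(t)=\prod_{c\text{ child of }v}A_{i(v)}H_c\,(t+g_c).
\end{equation}
Since the shifts $U_c$ are independent, induction on the tree gives
\begin{equation}
\label{eq:root}
\Pr[\,y(\tilde{\mathbf t})=u\,]=H_{\mathrm{root}}(0).
\end{equation}

Let $v$ be an internal non-root node, and let $i=i(v)$. At least one child of $v$ has a nonzero offset. Each nonzero offset is the difference of two queries, and its scale lies in range $i$. Call $v$ \emph{narrow} if all these scales are heavy, and \emph{wide} otherwise.
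\begin{itemize}
\item If $v$ is narrow, then by Lemma~\ref{lem:cuts}(iv), $s_i$ is main and $|g_c|<WL_i$ for all children $c$.
\item If $v$ is wide, then $d|g_c|\le\beta L_{i+1}$ for all children $c$. Indeed, by cleanliness, the offsets of diffuse scale have norm in $[2^{\lambda'}L_i,\,2^{-\lambda'}L_{i+1})$, and there is at least one of them. The other offsets have norm less than $WL_i\le2^{\lambda'}L_i$. Finally, $2^{\lambda'}\ge d/\beta$.
\end{itemize}

\section{Invariance under rearrangements}
\label{sec:invariance}

We now prove part (b) of Theorem~\ref{thm:invariance}. Fix the array $y$.

\subsection{Few ranges are critical}
\label{subsec:critical}

The next lemma is a standard oscillation inequality. We include the short proof.

\begin{lemma}
\label{lem:jump}
For every $H\colon[n]^d\to[0,1]$ and all indices $i_1<i_2<\dots$, we have
\[
\sum_k\|A_{i_k}H-A_{i_{k+1}}H\|_2^2\le34d .
\]
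\end{lemma}

\begin{proof}
Fix a nonzero frequency $\xi\in\Z_n^d$, and let $\omega$ be the largest distance from a coordinate of $\xi/n$ to an integer. Averaging over $[L]^d$ multiplies the Fourier coefficient at $\xi$ by a number $f_L$, which satisfies $|f_L|\le1$, $|f_L-1|\le\pi dL\omega$ and $|f_L|\le1/(2L\omega)$.

Consider the consecutive pairs $(L,L')=(L_{i_k},L_{i_{k+1}})$. If $L'\omega\le1$, then $|f_L-f_{L'}|\le2\pi dL'\omega$. As the lengths are distinct powers of two, these terms sum to at most $4\pi d$. If $L\omega\ge1$, then $|f_L-f_{L'}|\le1/(L\omega)$, and these terms sum to at most $2$. At most one pair is of neither kind. So $\sum|f_L-f_{L'}|\le4\pi d+4\le17d$, and therefore $\sum|f_L-f_{L'}|^2\le34d$. The zero frequency contributes nothing, and the lemma follows from Parseval's identity.
\end{proof}

Given $H$, split $\{0,\dots,K\}$ greedily into intervals, which we call \emph{runs}. The run that starts at $j$ ends just before the first $i>j$ with $\|A_iH-A_jH\|_2>\beta$. We call $A_jH$ a \emph{representative} of $H$. By Lemma~\ref{lem:jump} there are at most $J$ runs. Range $i$ is \emph{critical for $H$} if $i$ is the last index of its run. If it is not, then
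\begin{equation}
\label{eq:noncritical}
\|A_iH-A_{i+1}H\|_1\le2\beta .
\end{equation}

Next we build a bounded family of functions, which depends on $y$ but not on $\mathbf t$ or $u$. For each main $s_i$, let $\cG_i$ be the set of vectors of norm at most $WL_i$ whose coordinates are multiples of $\lceil\beta L_i/d\rceil$. Then $|\cG_i|\le(2dW/\beta+1)^d$, and every integer vector of norm at most $WL_i$ is within $\beta L_i/d$ of a member of $\cG_i$.

Let $\cH_0$ consist of the functions $t\mapsto\mathbf 1[y(t)=a]$ for $a\in\Sigma$. Let $\cH_{k+1}$ consist of $\cH_k$ and all products of at most $q$ functions of the following two kinds:
\begin{itemize}
\item representatives of functions in $\cH_k$;
\item functions $t\mapsto A_iH(t+g)$, where $H\in\cH_k$, $s_i$ is main and $g\in\cG_i$.
\end{itemize}
By induction, $|\cH_k|\le N_k$.

Call a range \emph{critical} if it is critical for some $H\in\cH_q$. There are at most $JN_q$ critical ranges. Call $\mathbf t$ \emph{good} if it is clean and none of its pairs has a diffuse scale in a critical range. By \eqref{eq:clean} and Lemma~\ref{lem:cuts}(v),
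\begin{equation}
\label{eq:good}
\Pr_{\mathbf t\sim\cQ}[\mathbf t\text{ is not good}]\le\eta/4+JN_q\theta=3\eta/8 .
\end{equation}
Write $\desc(v)$ for the number of proper descendants of a node $v$. It is less than $2q$.

\begin{lemma}
\label{lem:homogeneous}
Let $\mathbf t$ be good and let $u\in\Sigma^q$. If $c$ is a child of a wide node $v$ and $i=i(v)$, then
\[
\|A_iH_c-A_{i+1}H_c\|_1\le18q\beta .
\]
\end{lemma}

\begin{proof}
We first show by induction that for every non-root node $v$ of height $k$ there is $\hat H_v\in\cH_k$ with $\|H_v-\hat H_v\|_1\le4\beta\desc(v)$. For leaves, take $\hat H_v=H_v$. Let $v$ be internal, let $i=i(v)$, and consider the factor of \eqref{eq:feature} that belongs to a child $c$. Replacing $H_c$ by $\hat H_c$ changes this factor by at most $4\beta\desc(c)$ in $L^1$.

If $v$ is narrow, we also replace $g_c$ by a nearby member of $\cG_i$. By \eqref{eq:lip}, this costs at most $\beta$.

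If $v$ is wide, then range $i$ contains the diffuse scale of a pair of queries, so it is not critical. We replace $A_i\hat H_c$ by $A_{i+1}\hat H_c$, at a cost of $2\beta$ by \eqref{eq:noncritical}. We then drop the offset $g_c$, at a cost of $\beta$ by \eqref{eq:lip}. Finally we pass to the representative of the run that contains $i+1$, at a cost of $\beta$.

In both cases the product of the new factors lies in $\cH_k$, and the total error is at most $\sum_c4\beta(\desc(c)+1)=4\beta\desc(v)$. This completes the induction.

For a child $c$ of a wide node, we now have $\|H_c-\hat H_c\|_1\le8q\beta$, and \eqref{eq:noncritical} holds for $\hat H_c$. Hence $\|A_iH_c-A_{i+1}H_c\|_1\le16q\beta+2\beta\le18q\beta$.
\end{proof}

\subsection{Comparing an array with its rearrangement}

Let $\Gamma$ be the least power of two with $\Gamma\ge4dW/\beta$. The scale system $\cS$ consists of the pairs
\[
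(\Gamma L_i,\ L_{i+1}/\Gamma)\qquad\text{for those $0\le i<K$ with $\Gamma L_i<L_{i+1}/\Gamma$.}
\]
It does not depend on $y$. Its depth is at most $K$ and its width is at most $(n/L_K)\Gamma^{2K}\le W\Gamma^{2K}$. So its complexity is bounded in terms of $q,\delta,\eta$.

Write a given $\cS$-rearrangement as $\sigma=\sigma_{K-1}\circ\dots\circ\sigma_0$, where $\sigma_i$ belongs to the pair with index $i$, and is the identity if that pair is absent. Put
\[
\tau_i=\sigma_{K-1}\circ\dots\circ\sigma_i ,
\]
with $\tau_K$ the identity. The array $y'=\sigma y$ satisfies $y'\circ\tau_0=y$.

We need two estimates. First, bijections preserve the uniform measure, so \eqref{eq:rigid} gives
\begin{equation}
\label{eq:T1}
\Pr_t\big[\tau_i(t+g)\ne\tau_i(t)+g\big]\le\sum_{j\ge i}\frac{2dWL_i}{\Gamma L_j}\le\beta
\qquad\text{whenever }|g|\le WL_i .
\end{equation}
Second, let $k\le p$. Then $\tau_k=\tau_p\circ\phi$, where $\phi=\sigma_{p-1}\circ\dots\circ\sigma_k$ moves every point by at most $2L_p/\Gamma$. So $\phi$ sends at most a $4d/\Gamma$ fraction of any cube of side $L_p$ outside that cube. Therefore, for every $F\colon[n]^d\to[0,1]$,
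\begin{equation}
\label{eq:T2}
\|A_p(F\circ\tau_k)-A_p(F\circ\tau_p)\|_\infty\le\beta .
\end{equation}
By \eqref{eq:T1} we also have $\|(A_pF)\circ\tau_p-A_p(F\circ\tau_p)\|_1\le\beta$. Combining the last two bounds, for all $F,H\colon[n]^d\to[0,1]$ and $k\le p$,
\begin{equation}
\label{eq:smooth}
\|(A_pF)\circ\tau_p-A_pH\|_1\le\|F\circ\tau_k-H\|_1+2\beta .
\end{equation}

Fix a good tuple $\mathbf t$ and a word $u$. Let $H'_v$ be the functions defined by \eqref{eq:feature} for $y'$ in place of $y$.

\begin{lemma}
\label{lem:transport}
For every non-root node $v$ there is an index $k(v)\le p(v)$ such that
\[
\|H'_v\circ\tau_{k(v)}-H_v\|_1\le40q\beta\desc(v).
\]
\end{lemma}

\begin{proof}
For a leaf, $H'_v\circ\tau_0=H_v$. Let $v$ be internal and let $i=i(v)$. For each child $c$, write $G_c=A_iH_c$, $G'_c=A_iH'_c$ and $e_c=40q\beta\desc(c)$. Since $k(c)\le p(c)=i$, the induction hypothesis and \eqref{eq:smooth} give
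\begin{equation}
\label{eq:child}
\|G'_c\circ\tau_i-G_c\|_1\le e_c+2\beta .
\end{equation}

Suppose that $v$ is narrow, and take $k(v)=i$. We have $H'_v(\tau_i(t))=\prod_cG'_c(\tau_i(t)+g_c)$. As $|g_c|\le WL_i$, by \eqref{eq:T1} we may replace each factor by $G'_c(\tau_i(t+g_c))$, at a cost of $\beta$ in $L^1$. By \eqref{eq:child} we may then replace it by $G_c(t+g_c)$. The resulting product is $H_v(t)$, and the total error is at most $\sum_c(e_c+3\beta)$.

Suppose that $v$ is wide, and take $k(v)=i+1\le p(v)$. The map $\sigma_i^{-1}$ moves every point by at most $L_{i+1}/\Gamma$. By \eqref{eq:lip}, composing with it changes $A_{i+1}H_c$ by at most $\beta$. Lemma~\ref{lem:homogeneous} therefore gives
\[
\|G_c\circ\sigma_i^{-1}-G_c\|_1\le36q\beta+\beta\le37q\beta .
\]
Since $\tau_{i+1}=\tau_i\circ\sigma_i^{-1}$, this and \eqref{eq:child} imply
\[
\|G'_c\circ\tau_{i+1}-G_c\|_1\le e_c+2\beta+37q\beta .
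\]
As $|g_c|\le L_{i+1}$, we can now argue as in the narrow case, with $\tau_{i+1}$ in place of $\tau_i$. The total error is at most $\sum_c(e_c+40q\beta)=40q\beta\desc(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Part (a) is Lemma~\ref{lem:cost}. For part (b), let $\mathbf t$ be good, and let $c$ be a child of the root. Since $n\le WL_K$, every function $F$ satisfies $\|A_KF\|_\infty\le W^d\|F\|_1$. Together with Lemma~\ref{lem:transport}, and with \eqref{eq:T2} for $p=K$, this gives
\[
\|A_KH'_c-A_KH_c\|_\infty\le\beta+40qW^d\beta\desc(c).
\]
Summing over the children of the root and using \eqref{eq:root}, we get for every $u\in\Sigma^q$
\[
\big|\Pr[y'(\tilde{\mathbf t})=u]-\Pr[y(\tilde{\mathbf t})=u]\big|\le81q^2W^d\beta\le\frac{\eta}{4|\Sigma|^q}.
\]
So $\TV(y(\tilde{\mathbf t}),y'(\tilde{\mathbf t}))\le\eta/4$. Applying Lemma~\ref{lem:ideal} to each of the two arrays, we find that $\TV((y\circ\nu)(\mathbf t),(y'\circ\nu)(\mathbf t))\le\eta/2$ for every good $\mathbf t$. By \eqref{eq:good}, the expectation over $\mathbf t\sim\cQ$ is at most $\eta/2+3\eta/8<\eta$.
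\end{proof}

\subsection{Tolerant testability implies resilience}

\begin{lemma}
\label{lem:test-to-resilience}
Let $\Delta$ be $\Delta_S$, or $\Delta_E$ in the case of strings. For every $q$ and $\delta\in(0,1)$ there is $w$ for which the following holds. If $\cP$ has a $q$-query $(\eps,2\delta)$-tolerant test for arrays of side $n$, then there is a scale system $\cS$ of complexity at most $w$ such that
\[
\Delta(x,\cP)\le\delta\quad\Longrightarrow\quad\Delta(\sigma x,\cP)\le\eps+\delta
\]
for every array $x$ and every $\cS$-rearrangement $\sigma$.
\end{lemma}

\begin{proof}
For each outcome of its coins, the test is a decision tree of depth $q$. By querying all positions that appear in this tree, and adding dummy queries, we make it non-adaptive with exactly $|\Sigma|^q$ distinct queries. If there are fewer positions than this, the empty scale system works. Otherwise, apply Theorem~\ref{thm:invariance} to the distribution of the queries, with $\eta=1/4$.

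Let $\Delta(x,\cP)\le\delta$. The array $x\circ\nu$ is always $2\delta$-close to $\cP$, so the test accepts it with probability at least $2/3$. By part (b), the test accepts $(\sigma x)\circ\nu$ with probability at least $2/3-1/4>1/3$, over its coins and $\nu$. So for some outcome of $\nu$, the array $(\sigma x)\circ\nu$ is $\eps$-close to $\cP$. By part (a), $\sigma x$ is $(\eps+\delta)$-close to $\cP$.
\end{proof}

\section{Learning up to a shuffle}

\begin{lemma}
\label{lem:learn}
For every $w$ and $\gamma>0$ there are $w'$, $r$ and $N$ for which the following holds. For every scale system $\cS$ of complexity at most $w$, there is a canonical algorithm, with complexity at most $w'$ and parameter $r$, that outputs one of at most $N$ arrays. For every input $x$, with probability at least $2/3$ its output $\hat x$ satisfies $\Delta_H(\hat x,\pi x)\le\gamma$ for some $\cS$-shuffle $\pi$.
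\end{lemma}

\begin{proof}
Shrink $\cS$ by the least power of two that is at least $6d/\gamma$, and work with the new system. It has depth $D\le w$ and complexity at most some $w'=w'(w,\gamma)$. If $D=0$, the algorithm reads the whole input. Otherwise, at most a $\gamma/6$ fraction of the positions lie in truncated level-$D$ cells.

For two possible contents $X,X'$ of a level-$j$ block, let $\rho_j(X,X')$ be the least relative Hamming distance between $X'$ and an image of $X$ under shuffles of the levels below $j$. This is a pseudometric bounded by $1$. Now consider two possible contents of an untruncated level-$j$ cell, and the two uniform distributions on their blocks. By the Birkhoff--von Neumann theorem, the earthmover distance between these distributions, with respect to $\rho_j$, is attained by a permutation of the blocks. It therefore equals the least relative Hamming distance between the two contents under shuffles of the levels up to $j$.

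We construct, by induction on $j$, a rule that maps the sample of a level-$j$ block $X$ to a guess $\hat X$. The rule will have at most $n_j$ possible outputs, and will satisfy $\E\rho_j(\hat X,X)\le e_j$ for all $X$. For $j=1$ the block is read completely, so $e_1=0$ and $n_1\le|\Sigma|^{w'^d}$.

Given the rule for level $j$, choose $r_j$ so that $\sqrt{n_j/r_j}\le\zeta$, where $\zeta=\gamma/(12\cdot2^w)$. In each untruncated level-$j$ cell, apply the rule to $r_j$ samples of random blocks, and let $\hat P$ be the empirical distribution of the guesses. The expected total variation distance between $\hat P$ and the true distribution of a guess is at most $\zeta$. So the expected earthmover distance between $\hat P$ and the uniform distribution on the blocks of the cell is at most $e_j+\zeta$.

Among all possible contents of the cell, output one whose distribution of blocks is closest to $\hat P$, breaking ties in a fixed way. By the triangle inequality, the expected error in this cell is at most $2(e_j+\zeta)$. A level-$(j+1)$ block has at most $w'^d$ such cells. So for $j<D$ we may take
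\[
e_{j+1}=2(e_j+\zeta),\qquad n_{j+1}=(r_j+1)^{n_jw'^d}.
\]
For $j=D$ we do the same, and fill the truncated cells with a fixed letter. The expected error on the whole array is at most $2^{D+1}\zeta+\gamma/6\le\gamma/3$, and Markov's inequality gives the claim. We take $r=\max_jr_j$ and ignore the extra samples.
\end{proof}

\section{Resilience to estimability}

\subsection{Strings}

The next lemma transfers an edit script from a string to its shuffle.

\begin{lemma}
\label{lem:transfer}
Let $\cP\subseteq\Sigma^n$, and let $\cS$ be a scale system of depth $D$. Suppose that $\Delta_E(\sigma y,\cP)\le\eps$ for all $y\in\cP$ and all $\cS$-rearrangements $\sigma$. Let $\cS'$ be obtained by shrinking $\cS$ by $B$. Then for every $x\in\Sigma^n$ and every $\cS'$-shuffle $\pi$,
\[
|\Delta_E(\pi x,\cP)-\Delta_E(x,\cP)|\le\eps+D/B .
\]
\end{lemma}

\begin{proof}
The shuffles form a group, so it suffices to bound $\Delta_E(\pi x,\cP)$ from above. Let $y\in\cP$ be nearest to $x$. An optimal alignment gives possibly empty words $\varphi(0),\dots,\varphi(n-1)$, whose concatenation is $y$, such that
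\[
\sum_t\ed(x(t),\varphi(t))=\ed(x,y).
\]

We apply the levels of $\pi$ in increasing order, and update both the letters $x(t)$ and the words $\varphi(t)$. Consider the level that comes from the pair $(a_j,b_j)$ of $\cS$. Its cells have length at most $b_j/B$. Call a cell \emph{swollen} if its current words have total length more than $b_j$. All the words together have length $n$, so the swollen cells cover at most $n/B$ positions. We move the letters as the shuffle prescribes. In cells that are not swollen we move each word along with its letter, and in swollen cells we leave the words in place.

Changing a letter changes its edit distance from a word by at most $1$. So this step increases $\sum_t\ed(x(t),\varphi(t))$ by at most $n/B$.

The step also permutes the positions of the concatenation of the words. Every position stays within the words of its own cell, and is fixed if the cell is swollen. So it moves by at most $b_j$. The words of a block move together, so the permutation is a translation on each of at most $n/a_j+1\le2n/a_j$ intervals. It is thus an $(a_j,b_j)$-rearrangement.

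After all the levels, the letters spell $\pi x$, and the words spell a string $y'$ that is an $\cS$-rearrangement of $y$. We have $\ed(\pi x,y')\le\ed(x,y)+Dn/B$ and $\Delta_E(y',\cP)\le\eps$. The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strings}]
Lemma~\ref{lem:test-to-resilience}, applied with $\delta\le\eps$, shows that (1) implies (2). The implications from (3) to (4) and from (4) to (1) are immediate.

Assume (2). Given $\eps$, take a scale system $\cS$ of complexity at most $w$ as in the definition of multiscale resilience. Let $\cS'$ be obtained by shrinking it by the least power of two $B\ge w/\gamma$. Run the algorithm of Lemma~\ref{lem:learn} for $\cS'$ with error $\gamma$, and output $\Delta_E(\hat x,\cP)$. With probability at least $2/3$, this is within $\gamma$ of $\Delta_E(\pi x,\cP)$ for some $\cS'$-shuffle $\pi$. By Lemma~\ref{lem:transfer}, it is then within $\eps+2\gamma$ of $\Delta_E(x,\cP)$. Taking $\gamma=\eps$ gives (3).
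\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Apply Lemma~\ref{lem:test-to-resilience} with $\min\{\delta/2,\gamma/3\}$ in place of $\delta$. It gives a scale system, of complexity bounded in terms of $q,\delta,\gamma$, whose rearrangements keep the members of $\cP$ within $\eps+\gamma/3$ of $\cP$. Now use the estimator of the previous proof, with $\gamma/3$ in place of $\gamma$.
\end{proof}

\subsection{Images and higher dimensions}

\begin{proof}[Proof of Theorem~\ref{thm:images}]
Shuffles are rearrangements, so (1) implies (2) by Lemma~\ref{lem:test-to-resilience}. Clearly (3) implies (1).

Assume (2). Given $\eps$, take $\delta$ and $\cS$ as in the definition of shuffle resilience. Run the algorithm of Lemma~\ref{lem:learn} with $\gamma=\delta/4$, and accept if some $\cS$-shuffle of $\hat x$ is $(\delta/2)$-close to $\cP$. Suppose that the algorithm succeeds, so that $\Delta_H(\hat x,\pi x)\le\delta/4$ for some shuffle $\pi$.

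If $x$ is $(\delta/4)$-close to $\cP$, then $\pi^{-1}\hat x$ is $(\delta/2)$-close to $\cP$, and we accept. Conversely, suppose that we accept because $\pi'\hat x$ is $(\delta/2)$-close to $\cP$. Then $\pi'\pi x$ is $\delta$-close to $\cP$. Since $x$ is a shuffle of this array, $x$ is $\eps$-close to $\cP$. So we have a canonical $(\eps,\delta/4)$-tolerant test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}]
Assume (1), and fix $\eps$. By slide resilience, choose $\eps'$ so that $\Delta_S(x,\cP)\le2\eps'$ implies $\Delta_H(x,\cP)\le\eps$. Take an $(\eps',\delta_1)$-tolerant test in Hamming distance. Choose $\delta\le\eps'$ so that $\Delta_S(x,\cP)\le2\delta$ implies $\Delta_H(x,\cP)\le\delta_1$. Since $\Delta_S\le\Delta_H$, the same test is $(\eps',2\delta)$-tolerant in slide distance. By Lemma~\ref{lem:test-to-resilience}, there is a scale system of bounded complexity whose shuffles keep the members of $\cP$ within $2\eps'$ of $\cP$ in slide distance, and hence within $\eps$ in Hamming distance. This gives (2).

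Assume (2). Shuffles preserve the Hamming distance, so $|\Delta_H(\pi x,\cP)-\Delta_H(x,\cP)|\le\eps$ for all arrays $x$ and all shuffles $\pi$ of the corresponding system. By Lemma~\ref{lem:learn} with $\gamma=\eps$, the number $\Delta_H(\hat x,\cP)$ is a canonical estimate of $\Delta_H(x,\cP)$ with error $2\eps$. This gives both (3) and (4), and (4) implies (1).

Finally, assume (3). A canonical test accepts a shuffle of $y\in\cP$ with the same probability as it accepts $y$. So this shuffle is not $\eps$-far from $\cP$, which gives (2).
\end{proof}

\section{Codes for insertions and deletions}

\begin{proof}[Proof of Corollary~\ref{cor:codes}]
Put $\eps=\rho/10$. By Lemma~\ref{lem:test-to-resilience}, there is a scale system of bounded complexity such that every shuffle of a codeword is $2\eps$-close to $\mathcal C$. After shrinking it, we may assume that all its cells have length at most $\eps n$.

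Fix a codeword $y$. Any shuffle of $y$ can be reached by a sequence of steps, each of which swaps two blocks in one cell. Every string along the way is a shuffle of $y$, and so is $2\eps$-close to some codeword. A step changes at most $2\eps n$ letters, so consecutive codewords are within $6\eps<\rho$ of each other, and therefore equal. Hence every shuffle of $y$ is $2\eps$-close to $y$ itself.

By Lemma~\ref{lem:learn} with $\gamma=\eps$, there is a set of at most $N$ strings such that every codeword has a shuffle within $\eps$ of one of them. So every codeword is within $3\eps$ of one of these strings. No two codewords are within $3\eps$ of the same string, and so $|\mathcal C|\le N$.
\end{proof}

We finish by showing that tolerance is needed in Theorem~\ref{thm:strings}. We use the following result of Haeupler and Shahrasbi \cite{HS17}. For every $\zeta>0$ there is a finite alphabet over which, for every $n$, some string $s$ of length $n$ is \emph{$\zeta$-self-matching}. This means that every order-preserving matching between equal letters of two copies of $s$ has at most $\zeta n$ pairs $(t,t')$ with $t\ne t'$.

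\begin{proposition}
\label{prop:intolerant}
There is a string property that is testable in edit distance with $O(1/\eps)$ queries, but is not tolerantly testable in edit distance.
\end{proposition}

\begin{proof}
If $n$ is not a power of two, let $\cP$ contain all strings of length $n$. Otherwise, fix a $\frac14$-self-matching string $s$ of length $n$. Let $\cP$ consist of the $n$ strings $t\mapsto(c(t),s(t))$, where $c$ is a Hadamard codeword of length $n$.

The linearity test of \cite{BLR93}, together with spot checks of the second coordinate, tests $\cP$ in Hamming distance with $O(1/\eps)$ queries. Since $\Delta_E\le\Delta_H$, it is also a test in edit distance.

A common subsequence of two distinct members of $\cP$ uses at most $n/2$ pairs with $t=t'$, and at most $n/4$ other pairs. So their edit distance is at least $n/4$. As the number of members is unbounded, Corollary~\ref{cor:codes} shows that $\cP$ is not tolerantly testable.
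\end{proof}

\end{document}
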